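\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Rem}{\mathcal{R}}
\begin{document}

\title{Hartree--Fock crystals in the lowest Landau level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hartree--Fock ground state of the Coulomb gas in the lowest Landau level is a triangular Wigner crystal at every sufficiently small filling factor. The statement is exact at fixed filling factor. The competing states may have arbitrary periods, and the minimizer is unique up to translations and rotations. It is the projection onto the span of the lattice translates of one window, which is close to a Gaussian. The proof compares a state with a classical point process and uses a coercive form of the universal optimality of the triangular lattice.
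\end{abstract}
\maketitle

\section{Introduction}

Why particles at zero temperature form periodic patterns is a basic question of mathematical physics, and it is open for most models in the continuum \cite{BL}. Wigner predicted that a dilute electron gas crystallizes \cite{Wi}. We consider this problem for electrons in the plane which a strong magnetic field confines to the lowest Landau level.

We identify $\mathbb{R}^2$ with $\mathbb{C}$ and normalize the electron density to one. At {\it filling factor} $0<\nu<1$ the {\it lowest Landau level} $\mathcal{L}$ is the space of square integrable functions $F(z)e^{-\pi|z|^2/2\nu}$ with $F$ entire. It has an orthonormal basis $e_n=c_nz^ne^{-\pi|z|^2/2\nu}$ with $c_n>0$. The projection $P$ onto $\mathcal{L}$ satisfies $|P(x,y)|=\nu^{-1}e^{-\pi|x-y|^2/2\nu}$. The space is preserved by the {\it magnetic translations} and the rotations
\[
T_wf(z)=e^{i\pi\operatorname{Im}(z\overline w)/\nu}f(z-w),\qquad R_\theta f(z)=f(e^{-i\theta}z).
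\]
Write $\av$ for the mean of a periodic function and $\rho_A(x)=A(x,x)$. A {\it state} is an operator $0\le\gamma\le P$ with $\av\rho_\gamma=1$ that commutes with $T_w$ for all $w$ in some lattice $L$. The lattice is arbitrary and may depend on $\gamma$. The {\it Hartree--Fock energy} per electron in a neutralizing background is
\begin{equation}\label{HF}
E(\gamma)=\frac12\sum_{k\in L^*\setminus0}\frac{|\widehat{\rho}_\gamma(k)|^2}{|k|}-\frac12\av_x\int\frac{|\gamma(x,y)|^2}{|x-y|}\,dy,
\end{equation}
where $L^*$ is the dual lattice and $\widehat\rho_\gamma(k)=\av_x\rho_\gamma(x)e^{-2\pi ik\cdot x}$.

Our aim is to determine all minimizers of \eqref{HF} for small $\nu$. Let
\[
\Lambda=a(\mathbb{Z}+e^{i\pi/3}\mathbb{Z}),\qquad a=(4/3)^{1/4},
\]
be the triangular lattice of density one. Theorem \ref{main} shows that, up to motions of the plane, there is exactly one minimizer, and that it is the projection onto the span of an orthonormal system $\{T_\lambda\varphi:\lambda\in\Lambda\}$.

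This has been the expected answer since the work of Fukuyama, Platzman and Anderson \cite{FPA}, Yoshioka and Fukuyama \cite{YF}, Yoshioka and Lee \cite{YL}, and Maki and Zotos \cite{MZ}. These authors study instabilities of the uniform state or states of prescribed periodicity. To our knowledge global minimality has not been proved at any filling factor. Wigner crystallization is known for the quantum jellium on the line \cite{BrL,JJ}. In the plane, Theil proved crystallization for a class of classical potentials with a narrow well \cite{Th}. The classical Coulomb case follows, by a result of Petrache and Serfaty \cite{PS}, from the universal optimality of $\Lambda$. The latter was conjectured by Cohn and Kumar \cite{CK} and established in the recent preprint \cite{OAI}, see also \cite{FP}. We use it as an input.

The classical result describes only the limit $\nu\to0$. For $\nu>0$ the orbitals are deformed and overlap, and an expansion of the energy in powers of $\nu$ cannot exclude a small density of defects. We therefore bound every error by a small multiple of the deviation from the exact crystal.

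In Section 2 we prove a coercive inequality for classical point processes. In Section 3 we attach such a process to every state, construct the crystal and prove the main result. The last section contains some consequences and limitations.

\section{Point processes near the triangular lattice}

In this section we measure the distance of a point process from $\Lambda$ and show that the classical energy controls it.

\subsection{Basics on defects}
A {\it configuration} $Y$ is a locally finite set of points counted with multiplicity, and $Y(A)$ is the number of its points in $A$. A {\it process} is a random configuration whose law is invariant under a lattice of translations and whose counts on bounded sets have finite variance. Periodic sets are examples. We write $\langle\Phi\rangle_Y$ for the expectation per unit area of $\sum_{y\in Y}\Phi(Y,y)$, and
\[
n(Y)=\langle1\rangle_Y,\qquad e_U(Y)=\Big\langle\frac12\sum_{y'\ne y}U(y-y')\Big\rangle_Y .
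\]
Coinciding points count as distinct in this sum.

An {\it $\varepsilon$-lattice} is obtained from a congruent copy of $\Lambda$ by moving each point by at most $\varepsilon$. We call $Y$ {\it $(\varepsilon,R)$-regular} at $x\in\mathbb{R}^2$ if it agrees with an $\varepsilon$-lattice on the disc $B(x,R)$. Let $\varepsilon(Y,x)$ be the infimum of $1/100$ and of those $\varepsilon$ for which $Y$ is $(\varepsilon,10)$-regular at $x$. Put
\begin{gather*}
d(Y,x)=\varepsilon(Y,x)^2\big(1+Y(B(x,10))\big)^2,\qquad D_R(Y,x)=\int_{B(x,R+10)}d(Y,x')\,dx',\\
\D(Y)=\av_x\E\,d(Y,x),\qquad \Delta(Y)=\D(Y)+|n(Y)-1|.
\end{gather*}

\begin{lemma}\label{glue}
Let $R\ge1$ and $0<\varepsilon\le1/100$. With an absolute constant $C$:
\begin{enumerate}
\item[(a)] If $CR^2D_R(Y,x)^{1/2}\le\varepsilon$, then $Y$ is $(\varepsilon,R)$-regular at $x$.
\item[(b)] We have $(1+Y(B(x,R)))^2\le CR^4(1+D_R(Y,x))$. If $Y$ is not $(\varepsilon,R)$-regular at $x$, the left side is at most $CR^8\varepsilon^{-2}D_R(Y,x)$.
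\end{enumerate}
\end{lemma}
\begin{proof}
Every unit disc in $B(x,R+10)$ contains a point $x'$ with $\varepsilon(Y,x')\le D_R^{1/2}$. The approximating lattices at two neighbouring such points differ there by a shift and a rotation of size $O(D_R^{1/2})$. Chains of $O(R)$ discs give (a). For (b) integrate $Y(B(x',10))\le C(1+d(Y,x')^{1/2})$ over $B(x,R+10)$, and use (a).
\end{proof}
In particular a periodic set $X$ with $\D(X)=0$ is congruent to $\Lambda$.

A translation invariant function $\Phi(Y,y)$ is {\it $R$-local} if it has the following properties. It depends only on the points in $B(y,R)$, and $|\Phi(Y,y)|\le Y(B(y,R))$. On $\frac1{100}$-lattices it is rotation invariant, and it is a $C^2$ function of the positions whose first and second partial derivatives are bounded by one. The next lemma says that the first order variation of such a function cancels on average. Expansions of this kind in bond lengths go back to Theil \cite{Th}.

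\begin{lemma}\label{local}
There is an absolute constant $C_1$ such that for $R\ge1$ and $R$-local $\Phi$:
\begin{enumerate}
\item[(a)] $|\langle\Phi\rangle_Y-\Phi(\Lambda,0)|\le C_1R^{C_1}\Delta(Y)$.
\item[(b)] If $Y$ is $\frac12$-separated, then $\langle|\Phi-\Phi(\Lambda,0)|^2\rangle_Y^{1/2}\le C_1R^{C_1}\D(Y)^{1/2}$. Here $\Phi$ may take values in a Hilbert space.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $y\in Y$ good if the hypothesis of Lemma \ref{glue}(a) holds at $y$ with radius $20R$ and $\varepsilon=1/100$. By Lemma \ref{glue}(b) the other points, even when weighted with $Y(B(y,R))$, have density $O(R^C\D)$. At a good point $Y$ is within $O(R^2D_{20R}^{1/2})$ of a copy of $\Lambda$. The bound on the first derivatives gives (b).

For a bond $b$ between neighbours put $\ell_b=|b|^2-a^2$. Take a hexagonal patch of $\Lambda$ between $B(0,R+1)$ and $B(0,5R)$. Adding one triangle at a time, we see that a displacement field on it is, modulo infinitesimal motions, bounded by $CR^2$ times the largest first variation of an $\ell_b$. The differential of $\Phi$ at $\Lambda$ vanishes on infinitesimal motions. Hence at a good point
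\[
\Phi(Y,y)=\Phi(\Lambda,0)+\sum_bc_b\ell_b+O(R^CD_{20R}(Y,y)),\qquad\sum_b|c_b|\le CR^C.
\]
By averaging we may assume that the $c_b$ are invariant under rotation by $\pi/3$.

Now sum over the good points. Call a bond interior if all points within distance $10R$ are good. Every interior bond receives the same total coefficient $\frac13\sum c_b$, and the other bonds contribute $O(R^C\D)$. A nearly equilateral triangle has area
\begin{equation}\label{area}
\frac12+\frac1{4\sqrt3}\sum\ell_b+O\Big(\sum\ell_b^2\Big),
\end{equation}
where the sums run over its sides. The triangles formed by interior bonds have density $2n(Y)+O(R^C\D)$ and cover all but a fraction $O(R^C\D)$ of the plane. So the sum of $\ell_b$ over interior bonds is $O(R^C\Delta)$ per unit area. This proves (a).
\end{proof}

We say that $\Phi$ has {\it size} $\varepsilon$ if $\Phi=\varepsilon\sum_{j\ge0}2^{-(C_1+1)j}\Phi_j$ with $2^j$-local $\Phi_j$. Then Lemma \ref{local} holds with $2C_1\varepsilon$ in place of $C_1R^{C_1}$. In particular, a dyadic partition of unity gives for radial Schwartz functions
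\begin{equation}\label{schwartz}
|e_U(Y)-e_U(\Lambda)|\le\|U\|_*\,\Delta(Y),
\end{equation}
where $\|\cdot\|_*$ is a fixed Schwartz norm.

\subsection{Gaussian and Coulomb energies}
We need two known results. Put $G_t(x)=e^{-t|x|^2}$.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(a)] For every $t>0$ there is a real radial Schwartz function $f\le G_t$ with $\widehat f\ge0$, $f=G_t$ on $\Lambda\setminus0$ and $\widehat f=0$ on $\Lambda^*\setminus0$.
\item[(b)] The part of a square $S$ covered by $n$ congruent discs has area at most $nA(|S|/n)$. Here $A(v)$ is the area of the intersection of one disc with a concentric regular hexagon of area $v$.
\end{enumerate}
\end{theorem}
Part (a) is the universal optimality of $\Lambda$ from \cite{OAI}, see \cite[Proposition 4.1]{FP}. Part (b) is a case of the moment theorem of Fejes T\'oth \cite{FT}.

Let $n(Y)=1$. After a uniform random shift $Y$ is stationary, and its covariance measure is positive definite. Thus $2e_f(Y)+f(0)\ge\widehat f(0)$, and Poisson summation gives
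\begin{equation}\label{UO}
e_{G_t}(Y)\ge e_{G_t}(\Lambda)\qquad(t>0).
\end{equation}
For steep Gaussians we need more.

\begin{proposition}\label{steep}
There are $t_1,c>0$ such that for $t\ge t_1$ and $n(Y)=1$
\[
e_{G_t}(Y)-e_{G_t}(\Lambda)\ge ce^{-ta^2}\D(Y).
\]
\end{proposition}
\begin{proof}
Let $O_\beta(r)=\int_{\min(r,\beta)}^\beta(\beta^2-u^2)^{1/2}du$ be the common area of two discs of diameter $\beta$ at distance $r$, where $a<\beta<2a/\sqrt3$. Place such a disc at each point of $Y$. Since $\binom m2\ge m-1$, the energy $e_{O_\beta}(Y)$ is at least the area of a disc minus the covered fraction of the plane. For $\Lambda$ this is an equality. The function $A$ is concave, because $A'(v)$ is the fraction of the boundary of the hexagon inside the disc. By Theorem \ref{known}(b) and Jensen's inequality, $\Lambda$ minimizes $e_{O_\beta}$.

Put $s=t(r^2-a^2)$ and $\sigma=t(\beta^2-a^2)\in[1,2]$. As $t\to\infty$, the ratio $O_\beta(r)/O_\beta(a)$ tends to $(1-s/\sigma)_+^{3/2}$, locally uniformly and in $C^2$ near $s=0$. It is bounded by $C(1+|s|)^{3/2}$. Moreover
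\[
e^{-s}-(1-2s/3)_+^{3/2}\ge c\min(s^2,1)\qquad(s\le2).
\]
Let $g=e^{-s}1_{s\le2}$, and let $w$ be one of the functions
\[
\min(s^2,1)1_{s\le1},\qquad1_{s\le1},\qquad s1_{|s|\le1}.
\]
Fix a small $\epsilon>0$ and let $t$ be large. Choose $\sigma$ near $3/2$ and a positive multiple of $O_\beta$ with the same value and derivative at $s=0$ as $g\pm\epsilon w$. By the preceding estimates it lies below $g\pm\epsilon w$. Hence $\Lambda$ minimizes $e_{g\pm\epsilon w}$, that is,
\begin{equation}\label{three}
|e_w(Y)-e_w(\Lambda)|\le\Delta_0/\epsilon,\qquad\Delta_0=e_g(Y)-e_g(\Lambda).
\end{equation}

Call a pair of points a bond if $s\le1$, and close if $s<-1$. By \eqref{three} the density of close pairs is $O(\Delta_0)$ and the mean degree is $6+O(\Delta_0)$. The sums of $\ell_b$ and of $\ell_b^2$ over bonds that are not close are $O(\Delta_0)$ per unit area. All constants are independent of $t$.

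Counting in squares of side $1/2$ shows that the points with a close pair within distance $5$ have density and total degree $O(\Delta_0)$. Any other point has degree at most six; call it perfect if the degree is six. It follows that imperfect points have density $O(\Delta_0)$. The neighbours of a perfect point form a nearly regular hexagon, and no further point lies within distance $3a/2$. So if all points of $B(y,30)$ are perfect, then $Y$ is $(C\varepsilon,20)$-regular at $y$, where $\varepsilon^2$ is the sum of $\ell_b^2$ over this disc.

By \eqref{area} the triangles at such points $y$ cover all but a fraction $O(\Delta_0)$ of the plane. On them $d\le C\varepsilon^2$. Elsewhere $d(Y,x)$ is at most $C$ times one plus the number of close pairs in $B(x,10)$. Hence $\D(Y)\le C\Delta_0$.

Finally let $\chi\ge0$ be a smooth radial cutoff, equal to one for $r\le1.1a$ and to zero for $r\ge1.2a$. Then $\chi e^{-s}\ge g$ with equality on $\Lambda\setminus0$, and $\|(1-\chi)e^{-s}\|_*\to0$ as $t\to\infty$. Now apply \eqref{schwartz}.
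\end{proof}

\begin{proposition}\label{split}
For $0<\delta<1/10$ there is a decomposition $1/|x|=U+U_s+V$ into radial functions with the following properties.
\begin{enumerate}
\item[(i)] $U$ is a Schwartz function, constant on a disc $B(0,r_0)$ with $r_0<1/10$. The function $U_s\ge0$ is integrable and supported in $B(0,1/10)$.
\item[(ii)] $\widehat V\ge0$ is integrable and supported in $B(0,1)$, and $\|\nabla^2V\|_\infty\le\delta$.
\item[(iii)] There is $c_U>0$ with $e_U(Y)\ge e_U(\Lambda)+c_U\D(Y)$ whenever $n(Y)=1$.
\item[(iv)] $\sum_{\lambda\in\Lambda}\nabla^2U(\lambda)=kI$ with $k\ge2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Cut the integral $1/|x|=\int_0^\infty G_t(x)(\pi t)^{-1/2}dt$ at $t_0<t_1$ and $t_2>2t_1$. By \eqref{UO} and Proposition \ref{steep} the middle part satisfies (iii), with a constant independent of $t_0$ and $t_2$. Obtain $V$ from the first part by a smooth cutoff in frequency, and $U_s$ from the last part by a smooth cutoff in space. The two remainders tend to zero in the Schwartz space as $t_0\to0$ and $t_2\to\infty$. We add them to the middle part and call the sum $U$. For suitable $t_0,t_2$ we then have (ii) and, by \eqref{schwartz}, also (iii).

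The function $U$ has a local maximum at $0$, where $U_s$ tends to infinity. So we may move a nonnegative function supported near $0$ from $U_s$ to $U$ and make $U$ locally constant. This preserves (iii).

The sum in (iv) is a multiple of $I$ by symmetry. By Poisson summation the Laplacian of $V$ sums to zero over $\Lambda$. Hence $2k\ge\sum_{\lambda\ne0}|\lambda|^{-3}-2\delta\ge6a^{-3}-2\delta>4$.
\end{proof}

\section{Crystals in the lowest Landau level}

In this section we expand the energy around a projection built on a point set. For a periodic kernel $A$ put $\tr A=\av\rho_A$, and let $u\circ A$ have kernel $u(x-y)A(x,y)$. Inner products $(f,g)$ are linear in $g$, and $[x]=1+|x|$.

Put $J=V(0)-V$, so that $0\le J\le\delta|x|^2$. For selfadjoint $A=PAP$ define
\[
H_A=P\big((U+U_s)*\rho_A+(J-U-U_s)\circ A\big)P,\qquad\En(A)=\tfrac12\tr(H_AA).
\]
For every state
\begin{equation}\label{reduce}
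E(\gamma)=\En(\gamma)+\mathrm{const}+\frac12\sum_{k\in L^*\setminus0}\widehat V(k)|\widehat\rho_\gamma(k)|^2+\frac12V(0)\tr(\gamma-\gamma^2).
\end{equation}
The last two terms are nonnegative. They vanish for $\Lambda$-periodic projections, since the shortest vector of $\Lambda^*$ has length $a>1$. Thus it suffices to minimize $\En$.

The parameters are fixed in the following order: absolute constants $M$ (large) and $\delta$ (small), then $U$, then a small radius $\eta$. Finally $\nu$ is small in terms of all these. Constants $C$ are independent of $\eta$, $\nu$ and the state, while $C_\eta$ may depend on $\eta$. We put $B_x=B(x,\eta)$.

A unit vector $\psi\in\mathcal{L}$ is an {\it admissible window} if $R_{\pi/3}\psi=\psi$ and
\begin{equation}\label{adm}
|\psi(y)-e_0(y)|\le\nu^{1/2}e^{-|y|^2/\nu}+\nu^M[y]^{-M}.
\end{equation}
Let $X$ be a periodic $\frac12$-separated set, and abbreviate $\langle\cdot\rangle=\langle\cdot\rangle_X$. For $x\in X$ let $6\theta_x$ be an argument of $\sum(x'-x)^6$, summed over $x'\in X\cap B(x,1.2a)$, with $\arg0=0$. Put $\psi_x=T_xR_{\theta_x}\psi$. The Gram matrix $\mathcal{G}$ of these vectors has off-diagonal entries $O(\nu^M[x-x']^{-M})$. Hence the vectors $\varphi_x=\sum_{x'}\psi_{x'}(\mathcal{G}^{-1/2})_{x'x}$ are orthonormal, and
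\[
|\varphi_x(y)-\psi_x(y)|\le C\nu^{M-1}[y-x]^{-M}.
\]
Let $\Pi=\Pi_X=\sum\varphi_x\varphi_x^*$. For $X=\Lambda$ we have $\varphi_\lambda=T_\lambda\varphi_0$, and this is the construction of a projection from a normalized Gabor window in \cite{Ri,Bo,Lu}. We call $\psi$ {\it self-consistent} if $H_{\Pi_\Lambda}$ commutes with $\Pi_\Lambda$. Finally put
\[
F_x=\sum_{x'\in X}\nabla U(x-x'),\qquad b_x=(P-\Pi)\big(H_\Pi\varphi_x-F_x\cdot(y-x)\varphi_x\big).
\]

\begin{lemma}\label{window}
For an admissible window the following holds.
\begin{enumerate}
\item[(a)] $|\En(\Pi_X)-e_U(X)-\En(\Pi_\Lambda)+e_U(\Lambda)|\le C\nu\Delta(X)$.
\item[(b)] $\langle|F_x|^2\rangle\le C\D(X)$ and $\big\langle|\int_{B_x}(y-x)\rho_\Pi|^2\big\rangle\le C\nu^{10}\D(X)$.
\item[(c)] If $\psi$ is self-consistent, then $\langle\|b_x\|^2\rangle\le C\nu^2\D(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\En(\Pi)=\frac12\langle(\varphi_x,H_\Pi\varphi_x)\rangle$. Insert the binomial series for $\mathcal{G}^{-1/2}$. The direct and exchange interactions of $\psi_x$ with itself through $U+U_s$ cancel. Therefore
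\[
H_\Pi\varphi_x=P\Big(\Big(\sum_{x'\ne x}U*|\psi_{x'}|^2+J*|\psi_x|^2\Big)\psi_x\Big)+\text{overlap terms}.
\]
An overlap term contains two different windows evaluated at distance at most $1/10$ from each other. One of them is then at distance at least $1/5$ from its centre.

We check that in each quantity of the lemma the overlap terms add up to a function of size $O(\nu^{10})$. Each term is indexed by a tree of points of $X$ rooted at $x$. By \eqref{adm} an edge $x'x''$ carries a factor $C[x'-x'']^{-M+C}$, and an overlap carries a further factor $\nu^{M-C}$. All but boundedly many edges are overlaps. For dyadic $R$, restrict the sum to points that lie in $B(x,R/2)$ or can be reached from $x$ in at most $R$ steps shorter than $1.2a$. On $\frac1{100}$-lattices this selects a fixed hexagonal patch, and the angles $\theta_{x'}$ depend smoothly on the positions. Since $\psi=P\psi$, two derivatives in the positions cost at most a factor $(R/\nu)^C$ and a bounded number of powers of decay. So the difference of two successive truncations is $O(\nu^{10}R^{-M/2})$ times a $CR$-local function, as required for large $M$.

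We turn to the main terms. The density $|\psi|^2$ has mean zero and second moment $O(\nu)$. By Taylor's formula
\[
\iint U(y-y')|\psi_x(y)|^2|\psi_{x'}(y')|^2\,dy\,dy'-U(x-x')=O(\nu[x-x']^{-M/2}).
\]
The same bound holds for two derivatives in $x,x',\theta_x,\theta_{x'}$, which fall on $U$ after a change of variables. The term with $J$ is a constant of order $\nu$. Hence (a) follows from Lemma \ref{local}(a).

For (b) and (c) we move $x$ to the origin and rotate by $-\theta_x$. The six choices of $\theta_x$ give the same values on $\Lambda$, so the choice does not affect Lemma \ref{local}(b). The force $F_x$ has size $O(1)$, and the dipole in (b) consists of overlap terms only. Up to overlap terms $b_x=(P-\psi_x\psi_x^*)(f_x\psi_x)$, where
\[
f_x(y)=J*|\psi_x|^2(y)+\sum_{x'\ne x}\big(U*|\psi_{x'}|^2(y)-U(x-x')-\nabla U(x-x')\cdot(y-x)\big).
\]
Taylor's formula shows as before that $b_x$ has size $O(\nu)$. On $\Lambda$ the force and the dipole vanish by symmetry, and $b_x$ vanishes if $\psi$ is self-consistent. Now apply Lemma \ref{local}(b).
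\end{proof}

Next we locate the electrons of a state $\gamma$. Passing to a sublattice, we assume that $L$ is $\frac12$-separated. A point $x$ is a {\it centre} of $\gamma$ if
\begin{equation}\label{centre}
\Big|\int_{B_x}\rho_\gamma-1\Big|\le\eta,\qquad\int_{B_x}(y-x)\rho_\gamma(y)\,dy=0.
\end{equation}
A set $X$ is {\it adapted} to $\gamma$ if it is a maximal $L$-periodic $\frac12$-separated set of centres. Such a set exists, though it may be empty.

Fix an adapted $X$ and an admissible $\psi$. We cut off the tails of the orbitals by an isometry. Let $\widetilde\varphi_x$ be the normalized restriction of $\psi_x$ to $B_x$, and put
\begin{gather*}
\widetilde\Pi=\sum\widetilde\varphi_x\widetilde\varphi_x^*,\qquad S=(P-\Pi)\widetilde\Pi(P-\Pi),\\
W=\Big(\sum\widetilde\varphi_x\varphi_x^*+(1-\widetilde\Pi)(P-\Pi)\Big)(P-S)^{-1/2}.
\end{gather*}
Note that $(P-\Pi)\widetilde\varphi_x=(P-\Pi)(\widetilde\varphi_x-\varphi_x)$. Hence the binomial series for the inverse square root on $\mathcal{L}$ converges, and
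\begin{equation}\label{W}
W^*W=P,\qquad W\varphi_x=\widetilde\varphi_x,\qquad|(W-P)(x,y)|\le\nu^{M/2}[x-y]^{-M}.
\end{equation}
Write $\widetilde A=WAW^*$. Then $|\rho_{\widetilde\gamma}-\rho_\gamma|\le\nu^{10}$.

Let $Z$ be the determinantal process with kernel $\widetilde\gamma$. We recall its basic properties from \cite{HKPV}. Its intensity is $\rho_{\widetilde\gamma}$ and its pair density is $\rho_{\widetilde\gamma}(x)\rho_{\widetilde\gamma}(y)-|\widetilde\gamma(x,y)|^2$. So counts in disjoint sets are nonpositively correlated. The count in a bounded set is distributed as a sum of independent Bernoulli variables.

Let $\kappa$ collapse each disc $B_x$, $x\in X$, to its centre and fix all other points. The process $Y=\kappa(Z)$ has $n(Y)=1$ and inherits the last two properties. We compare it with $X$ by means of the signed measure
\[
\xi=\kappa_*\rho_{\widetilde\gamma}-\delta_X,\qquad\xi^*(x)=\int[y-x]^{-5}d|\xi|(y),
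\]
where $\delta_X=\sum_{x\in X}\delta_x$. Let $\|\xi\|$ be its total variation per unit area. Since $1_{N=0}=1-N+(N-1)_+$, condition \eqref{centre} and Lemma \ref{glue} give
\begin{equation}\label{occupied}
\PP(x\notin Y)\le2\eta+C\,\E D_3(Y,x)\qquad(x\in X).
\end{equation}

\begin{lemma}\label{dpp}
\begin{enumerate}
\item[(a)] For $x\in X$ and $\eta\le r\le1/10$ we have
\[
\E\big(Y(B(x,r))-1\big)^2\le C_r\,\E D_3(Y,x),
\]
where $C_r$ depends only on $r$.
\item[(b)] $\Delta(X)+\|\xi\|+\langle(\xi^*)^2\rangle\le C_\eta\D(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $D=\E D_3(Y,x)$. By Lemma \ref{glue}(b) we may assume that $D$ is small in terms of $r$. Let $\varepsilon$ be a small multiple of $r$, and let $G$ be the event that $Y$ is $(\varepsilon,3)$-regular at $x$. Put $N=Y(B(x,r))$, and let $N'$ count the points $y$ with $||y-x|-a|\le2\varepsilon$.

On $G$ we have $N\le1$ and $N'\le6$, and $x\in Y$ implies $N'=6$. Also $N'=6$ implies $N=1$, because the six points then come from a lattice hexagon whose centre is within $C\varepsilon$ of $x$. The complement of $G$ contributes $O_r(D)$ to all moments of order at most two. With $u=\PP(G\cap\{N=0\})$, nonpositive correlation gives
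\[
u-C_rD\le\E\big((1-N)(6-N')\big)\le\E(1-N)\,\E(6-N')\le\tfrac12(u+C_rD).
\]
The last step uses $|\E(6-N')|\le1/2$, which follows from \eqref{occupied}. Thus $u\le3C_rD$, and (a) follows.

(b) Fix $x_0$ and a large $R=R(\eta)$, and put $D=\E D_{R+1}(Y,x_0)$. It suffices to show that
\begin{equation}\label{pointwise}
|\xi|(B(x_0,1))+|\xi|(B(x_0,1))^2+d(X,x_0)\le C_\eta D+2\,\E\,d(Y,x_0),
\end{equation}
to average over $x_0$, and to note that $|n(X)-1|\le\|\xi\|$. Again we may assume that $D$ is as small as we wish in terms of $\eta$ and $R$.

We first show that $Y$ is close to a deterministic lattice. Let $\varepsilon=R^{-3}$. With probability near one $Y$ is $(\varepsilon,R+1)$-regular at $x_0$. On $B(x_0,R+2)$ every copy of $\Lambda$ is within $\varepsilon$ of one of $O(R^{10})$ fixed copies. So there is a copy $\Lambda'$ such that, with probability at least $R^{-11}$, the closed $2\varepsilon$-discs around the $m$ points of $\Lambda'\cap B(x_0,R)$ are all occupied.

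The total count $N$ in these discs is a sum of independent Bernoulli variables. Hence $\PP(N\ge m)\le\exp(-(m-\E N)_+^2/2m)$, and $\E N\ge m-CR\sqrt{\log R}$. Multiple occupation contributes $O_R(D)$ to $\E N$. As $m$ is comparable to $R^2$, there are two adjacent discs which are both occupied with probability $1-O(R^{-1}\sqrt{\log R})$. Two adjacent points determine a copy of $\Lambda$. So for large $R$, with probability at least $1-\eta^2$, the configuration $Y$ agrees on $B(x_0,30)$ with a perturbation of $\Lambda'$ by less than $\eta^2$.

By \eqref{occupied} every point of $X\cap B(x_0,29)$ lies within $\eta^2$ of $\Lambda'$. Conversely, suppose that $z\in\Lambda'\cap B(x_0,25)$ has no point of $X$ within $\eta^2$. Then it has none within distance one, so $\kappa$ is the identity on $B(z,1/4)$. Thus $\rho_\gamma$ has mass at least $1-2\eta^2$ on $B(z,\eta^2)$ and at most $1+2\eta^2$ on $B(z,1/4)$. The function
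\[
x\mapsto\int(1-|y-x|^2/\eta^2)_+\rho_\gamma(y)\,dy
\]
therefore has a local maximum of height at least $1-\eta$ within $2\eta$ of $z$. This point is a centre, contrary to the maximality of $X$.

Consequently $Y=X$ on $B(x_0,10)$ whenever $Y$ is $(\varepsilon,R+1)$-regular at $x_0$ and contains $X\cap B(x_0,20)$. By (a) with $r=\eta$ this fails with probability at most $C_\eta D\le1/2$. Together with Lemma \ref{glue}(b) this gives \eqref{pointwise}.
\end{proof}

We split $Q=\gamma-\Pi$ into blocks, as in \cite{BBHS}. Write $Q=Q_+-Q_-+Q_o$, where
\begin{gather*}
Q_+=(P-\Pi)\gamma(P-\Pi)\ge0,\qquad Q_-=\Pi(P-\gamma)\Pi\ge0,\\
Q_o=\sum(q_x\varphi_x^*+\varphi_xq_x^*),\qquad q_x=(P-\Pi)\gamma\varphi_x.
\end{gather*}
Put $h_x=(\varphi_x,Q_-\varphi_x)\le1$ and $\N=\tr(Q_++Q_-)$. From $\gamma^2\le\gamma$ we get $\|q_x\|^2\le h_x$ and $\tr Q^2\le\N$. Since $\En$ is quadratic,
\begin{equation}\label{expand}
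\begin{split}
\En(\gamma)&=\En(\Pi)+2\re\langle(q_x,H_\Pi\varphi_x)\rangle+\Rem,\\
\Rem&=\tr\big(H_\Pi(Q_+-Q_-)\big)+\En(Q).
\end{split}
\end{equation}
The following estimate is the main step. It does not assume that $Q$ is small.

\begin{proposition}\label{second}
For suitable $\delta,\eta$ there is $c>0$ such that for small $\nu$, every admissible window, every state and every adapted set satisfy
\[
\Rem+2\re\big\langle(q_x,F_x\cdot(y-x)\varphi_x)\big\rangle\ge e_U(\Lambda)-e_U(X)+c\big(\Delta(X)+\nu\N\big).
\]
\end{proposition}
\begin{proof}
Put
\[
n_x=\int_{B_x}\rho_{\widetilde Q_+},\qquad m_x=\int_{B_x}|y-x|^2\rho_{\widetilde Q_+}.
\]
We have $\rho_{\widetilde Q_-}=\sum h_x|\widetilde\varphi_x|^2$. The density of $\widetilde Q_o$ is supported in the discs and has integral zero on each of them. So $\xi(\{x\})=n_x-h_x$, and $\xi=\rho_{\widetilde Q_+}$ outside the discs. In particular
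\begin{equation}\label{count}
n_x\le2,\qquad m_x\le2\eta^2,\qquad\langle h\rangle\le\langle n\rangle+\|\xi\|,\qquad\N\le2\langle n\rangle+\|\xi\|.
\end{equation}
We call an error {\it negligible} if it is bounded by $C_\eta\sqrt\nu\,(\D(Y)+\langle m\rangle+\nu\N)$. We use Lemma \ref{dpp}(b) freely to recognize such errors.

{\it Step 1: an uncertainty bound.} The operator $P1_{B_x}(|y-x|^2-1.9\nu/\pi)P$ is diagonal in the basis $T_xe_j$. The mean of $|y|^2$ under $|e_j|^2$, conditioned on $B_0$, increases with $j$. For $j=1$ it is asymptotic to $2\nu/\pi$. So the operator is at least $-\nu(T_xe_0)(T_xe_0)^*$.

Now $Q_+\varphi_x=0$, and by \eqref{adm} the vectors $T_xe_0-\varphi_x$ have Bessel bound $O(\nu^2)$. Taking the trace against $Q_+$ and using \eqref{W} and \eqref{count}, we find
\begin{equation}\label{unc}
1.9\frac\nu\pi\langle n\rangle\le\langle m\rangle+C\nu^3\N,\qquad\nu\N\le4\langle m\rangle+2\nu\|\xi\|.
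\end{equation}

{\it Step 2: removing $J$ and the tails.} The contribution of $J$ to $\En(Q)$ is nonnegative. Schur's test gives $\|J\circ\Pi\|\le C_0\delta\nu$ with an absolute $C_0$, and we choose $C_0\delta\le1/100$. By \eqref{unc} the contribution of $J$ to $\Rem$ is at least $-0.04\langle m\rangle$, up to a negligible error.

For a symmetric function $u(x,y)$ put
\begin{align*}
\mathcal{B}_u(A,A')&=\av_x\int u(x,y)\big(\rho_A(x)\rho_{A'}(y)-\re A(x,y)\overline{A'(x,y)}\big)dy,\\
\Rem_u&=\mathcal{B}_u(\widetilde\Pi,\widetilde Q_+-\widetilde Q_-)+\tfrac12\mathcal{B}_u(\widetilde Q,\widetilde Q)\\
&=\tfrac12\mathcal{B}_u(\widetilde\gamma,\widetilde\gamma)-\tfrac12\mathcal{B}_u(\widetilde\Pi,\widetilde\Pi)-\mathcal{B}_u(\widetilde\Pi,\widetilde Q_o).
\end{align*}
The rest of $\Rem$ equals $\Rem_{U+U_s}+O(\nu^{10}\N)$. For the terms linear in $Q_\pm$ this follows from \eqref{W} and Schur's test. For the quadratic term we use that kernels $K,K'$ dominated by $g(x-y),g'(x-y)$ satisfy, by Cauchy--Schwarz,
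\[
\sup_z\av_x|(KQK'^*)(x,x+z)|^2\le\|g\|_1\|g'\|_1\|g\|_2\|g'\|_2\tr Q^2.
\]
This gives, uniformly in $z$,
\begin{equation}\label{tails}
\av_x|Q(x,x+z)|^2\le C\nu^{-1}\N,\qquad\av_x|(\widetilde Q-Q)(x,x+z)|^2\le\nu^{30}\N,
\end{equation}
and $U+U_s$ is integrable.

{\it Step 3: the classical energy.} Put $U^\kappa(x,y)=U(\kappa x-\kappa y)$ and $U^\flat=U-U^\kappa$. In $\mathcal{B}_u(\widetilde\Pi,\widetilde\Pi)$ and $\mathcal{B}_u(\widetilde\Pi,\widetilde Q_o)$ both variables lie in the discs. Within one disc the direct and exchange integrals cancel. Between two different discs there is no exchange term, $U_s$ vanishes and $U^\kappa$ is constant. By Proposition \ref{split}(iii),
\[
\Rem_{U_s}\ge0,\qquad\Rem_{U^\kappa}=e_U(Y)-e_U(X)\ge e_U(\Lambda)-e_U(X)+c_U\D(Y).
\]

It remains to treat $U^\flat$. We have $|U^\flat|\le C\eta$. It vanishes unless one variable lies in some $B_x$ and the other outside $B(x,r_0/2)$. The integral of $|\widetilde\gamma|^2$ over $A\times A^c$ is at most the variance of $Z(A)$. By Lemma \ref{dpp}(a) with $r=r_0/2$, the exchange part of $\Rem_{U^\flat}$ is therefore at least $-C\eta\D(Y)$.

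{\it Step 4: the direct part of $\Rem_{U^\flat}$.} Write
\[
\rho_{\widetilde\Pi}=\delta_X+s,\qquad\rho_{\widetilde Q_+-\widetilde Q_-}=\xi+\sigma^d,\qquad\rho_{\widetilde Q_o}=\sigma^o,\qquad\sigma=\sigma^d+\sigma^o.
\]
The measures $s,\sigma^d,\sigma^o$ are supported in the discs and have mass zero on each. Let $I(\mu,\mu')$ be $\iint U(x-y)\,d\mu\,d\mu'$ per unit area. The direct part equals
\begin{equation}\label{direct}
I(\delta_X+\xi,\sigma^d)+I(\xi,\sigma^o)+I(s,\xi+\sigma^d)+\tfrac12I(\sigma,\sigma).
\end{equation}
Let $p^d_x,p^o_x,p_x$ be the dipole moments of $\sigma^d,\sigma^o,\sigma$ on $B_x$. The dipole moments of $s$ vanish. We have
\[
|p_x^d|\le(m_xn_x)^{1/2},\qquad\int_{B_x}|y-x|^2d|\sigma^o|\le C\nu h_x^{1/2}.
\]
By \eqref{centre}, Lemma \ref{window}(b) and \eqref{tails} we also have
\begin{equation}\label{dipole}
\langle|p_x|^2\rangle\le C\nu^{10}(\N+\D(X)).
\end{equation}

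Since $\|U*s\|_{C^2}\le C\nu$, the third term of \eqref{direct} is bounded by
\[
C\nu\big(\|\xi\|+\langle(mn)^{1/2}+m+\nu h\rangle\big),
\]
which is negligible. Taylor's formula in both variables bounds the fourth term by $C\langle|p|^2+m^2+\nu^2h\rangle$. This is at most $C\eta^2\langle m\rangle$ plus a negligible error. The second term is $\langle\nabla(U*\xi)(x)\cdot p^o_x\rangle$, up to the negligible error $C\nu\langle h^{1/2}\xi^*\rangle$.

Put $\Psi=U*(\delta_X+\xi)=\E\sum_{y'\in Y}U(\cdot-y')$ and $\omega_x=\sup_{B_x}\|\nabla^2\Psi-kI\|$. The second moment $v$ of $|\widetilde\varphi_x|^2$ is at most $1.01\nu/\pi$. By Taylor's formula the first term of \eqref{direct} is at least
\begin{equation}\label{harm}
\langle\nabla\Psi(x)\cdot p_x^d\rangle+\frac k2\big(0.9\langle m\rangle-1.1v\langle h\rangle\big)-C\eta^2\langle\omega1_{\omega>k/10}\rangle.
\end{equation}
By \eqref{count}, \eqref{unc} and $k\ge2$, the middle term is at least $0.3\langle m\rangle$ up to a negligible error.

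To bound $\omega_x$, use Proposition \ref{split}(iv) to choose a large $R_1$ and a small $\varepsilon_1$, both independent of $\eta$. If $Y$ is $(\varepsilon_1,R_1)$-regular at $x$ and contains $x$, then the points of $B(x,R_1)$ produce a Hessian within $k/100$ of $kI$ on $B_x$. The other events are covered by \eqref{occupied} and Lemma \ref{glue}(b). For the points outside $B(x,R_1)$ we use $Y(B(x',1))\le C+Cd(Y,x')$. For small $\eta$ this gives
\[
\omega_x\le\frac k{20}+C\int[x'-x]^{-5}\,\E\,d(Y,x')\,dx'.
\]
Hence the last term of \eqref{harm} is at least $-C\eta^2\D(Y)$.

{\it Step 5: conclusion.} By \eqref{W} and Lemma \ref{window}(b), the term added to $\Rem$ in the statement is $\langle F_x\cdot p_x^o\rangle$ up to a negligible error. As $\nabla\Psi(x)=F_x+\nabla(U*\xi)(x)$, the three dipole terms add up to $\langle\nabla\Psi(x)\cdot p_x\rangle$. This is negligible by \eqref{dipole}. So, up to negligible errors, the left side of the asserted inequality is at least
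\[
e_U(\Lambda)-e_U(X)+(c_U-C\eta)\D(Y)+(0.26-C\eta^2)\langle m\rangle.
\]
Choose $\eta$ and then $\nu$ small, and apply \eqref{unc} and Lemma \ref{dpp}(b).
\end{proof}

The same estimate provides the invertibility needed to construct the crystal.

\begin{proposition}\label{exist}
For small $\nu$ there is a self-consistent admissible window.
\end{proposition}
\begin{proof}
We start with an approximate solution. The function $\Omega=J+\sum_{\lambda\ne0}U(\cdot-\lambda)$ has bounded derivatives and is invariant under $R_{\pi/3}$. Its Hessian at $0$ is $k'I$ with $k'\ge2$. Consider the equation
\begin{equation}\label{hartree}
P\big((\Omega*|\psi|^2)\psi\big)=\mu\psi,\qquad\|\psi\|=1,\qquad R_{\pi/3}\psi=\psi.
\end{equation}
In the variable $u=y/\sqrt\nu$ the potential is a constant plus $\frac12\nu k'|u|^2$ plus higher powers of $\nu$. Their coefficients are polynomials in $u$ and in the moments of $|\psi|^2$. The operator $P|u|^2P$ has the simple eigenvalues $(n+1)/\pi$.

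So \eqref{hartree} can be solved order by order with $\psi$ proportional to $e_0+\sum_j\nu^j\psi^{(j)}$, where $\psi^{(j)}$ is a finite combination of $e_6,e_{12},\dots$. Invariant polynomials of degree less than six are radial, so $\psi^{(1)}=0$. Truncation at a high order gives, for any prescribed $A$, an admissible window whose orthonormalization $\varphi=\varphi_0$ and projection $\Pi=\Pi_\Lambda$ satisfy
\begin{equation}\label{residual}
\|[y]^M(P-\Pi)H_\Pi\varphi\|=O(\nu^A).
\end{equation}
Indeed, this window is a polynomial times a Gaussian, so all overlap terms are exponentially small. The exponents $C$ below do not depend on $A$.

Let $\mathcal{K}$ be the space of $R_{\pi/3}$-invariant vectors in the range of $P-\Pi$, viewed as a real Hilbert space. Let $\mathcal{K}_M$ be its dense subspace with norm $\|[y]^Mq\|$. For small $q\in\mathcal{K}_M$ let $\Pi(q)$ project onto the span of the vectors $T_\lambda(\varphi+q)$, and put
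\[
\mathcal{F}(q)=(P-\Pi)(P-\Pi(q))H_{\Pi(q)}(\varphi+q).
\]
Sequences on $\Lambda$ that are square summable with weight $[\lambda]^M$ form a convolution algebra. So the Neumann series for the Gram matrix shows that $\mathcal{F}$ is a smooth map into $\mathcal{K}_M$, with second derivative $O(\nu^{-C})$ on a ball of radius $\nu^C$. Its derivative at $0$ is
\[
\mathcal{H}q=(P-\Pi)\Big(H_\Pi q-\sum_\lambda(T_\lambda\varphi,H_\Pi\varphi)T_\lambda q+H_{K+K^*}\varphi\Big),
\]
where $K=\sum_\lambda(T_\lambda q)(T_\lambda\varphi)^*$.

Consider the states $\gamma_t=e^{t(K-K^*)}\Pi e^{-t(K-K^*)}$. For small $t$ the points of $\Lambda$ are centres by symmetry, and every centre is within $2\eta$ of $\Lambda$. So $\Lambda$ is adapted to $\gamma_t$. Up to higher orders in $t$ we have $Q=t(K+K^*)$, $Q_+=t^2KK^*$ and $Q_-=t^2K^*K$. Hence $\Rem=t^2\re(q,\mathcal{H}q)+O(t^3)$ and $\N=2t^2\|q\|^2+O(t^3)$. Proposition \ref{second} gives
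\[
\re(q,\mathcal{H}q)\ge2c\nu\|q\|^2.
\]

Extend $\mathcal{H}$ to $L^2(\mathbb{R}^2)$ by the identity on $\mathcal{K}^\perp$. By the explicit formula, it differs from the identity by a linear and an antilinear integral operator with kernels $O(\nu^{-C}[\,|x|-|y|\,]^{-2M})$. In particular it is bounded, and $\|\mathcal{H}^{-1}\|=O(\nu^{-1})$. Conjugation by the weight $\min(1+\epsilon|y|,l)^M$ changes $\mathcal{H}$ by $O(\epsilon\nu^{-C})$ in norm, uniformly in $l\ge1$. Take for $\epsilon$ a high power of $\nu$ and let $l\to\infty$. It follows that $\mathcal{H}^{-1}$ has norm $O(\nu^{-C})$ on $\mathcal{K}_M$.

For large $A$, \eqref{residual} and the contraction principle give a zero $q$ of $\mathcal{F}$ of norm $O(\nu^{A-C})$. As $\|\Pi(q)-\Pi\|<1$, the operator $P-\Pi$ is injective on the range of $P-\Pi(q)$. So $H_{\Pi(q)}(\varphi+q)$ lies in the range of $\Pi(q)$, and by periodicity this range is invariant. Finally $q=Pq$ gives $|q(y)|=O(\nu^{A-C}[y]^{-M})$. Thus the normalization of $\varphi+q$ is admissible and self-consistent.
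\end{proof}

\begin{theorem}\label{main}
There are $\nu_0,c>0$ with the following property. For $0<\nu<\nu_0$ there is $\varphi\in\mathcal{L}$ with $R_{\pi/3}\varphi=\varphi$ and $\|\varphi-e_0\|=O(\nu)$ such that $\{T_\lambda\varphi:\lambda\in\Lambda\}$ is orthonormal and the projection
\[
\gamma_\nu=\sum_{\lambda\in\Lambda}(T_\lambda\varphi)(T_\lambda\varphi)^*
\]
minimizes the Hartree--Fock energy among all states. The minimizers are exactly the operators $T_wR_\theta\gamma_\nu R_\theta^*T_w^*$. More precisely, for every state $\gamma$ and every set $X$ adapted to it,
\begin{equation}\label{stable}
E(\gamma)-E(\gamma_\nu)\ge c\big(\Delta(X)+\nu\tr(\gamma-\Pi_X)^2\big).
\end{equation}
\end{theorem}
\begin{proof}
Build all projections $\Pi_X$ from the window of Proposition \ref{exist}, and put $\gamma_\nu=\Pi_\Lambda$. By \eqref{expand} and Proposition \ref{second},
\[
\En(\gamma)\ge\En(\Pi_X)-e_U(X)+e_U(\Lambda)+2\re\langle(q_x,b_x)\rangle+c\big(\Delta(X)+\nu\N\big).
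\]
By Lemma \ref{window}(a) the first three terms add up to at least $\En(\gamma_\nu)-C\nu\Delta(X)$. By Lemma \ref{window}(c) the fourth is bounded by
\[
C\nu\,\N^{1/2}\Delta(X)^{1/2}\le C\sqrt\nu\,\big(\Delta(X)+\nu\N\big).
\]
For small $\nu$ both errors are absorbed, and \eqref{reduce} gives \eqref{stable}. If $\gamma$ is a minimizer, then $X$ is congruent to $\Lambda$ and $\gamma=\Pi_X$. So $\gamma$ is the image of $\gamma_\nu$ under a motion. Conversely, $E$ is invariant under motions.
\end{proof}

Thus the triangular periodicity imposed in \cite{YF,YL,MZ} involves no loss of energy at small filling factor. No superlattice, and no positive density of vacancies or dislocations, lowers the Hartree--Fock energy.

\section{Final remarks}

At fixed field the substitution $\gamma\mapsto P-\gamma$ changes \eqref{HF} by a constant depending only on the density, because $P(|x|^{-1}\circ P)P$ is a multiple of $P$. After rescaling, Theorem \ref{main} therefore also determines the minimizers for $1-\nu_0<\nu<1$. They are triangular crystals of holes.

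Under the Bargmann transform $\{T_\lambda\varphi\}$ becomes an orthonormal Gabor system over a lattice of covolume $1/\nu$. By the correspondence in \cite{Lu}, $\gamma_\nu$ is a Rieffel projection of trace $\nu$ in the noncommutative torus $\mathcal{A}_\nu$. Replacing our window by the Gaussian gives the hexagonal analogue of Boca's projection \cite{Bo}.

We have not estimated $\nu_0$. Our result concerns the Hartree--Fock functional only. Correlations are expected to lower the energy \cite{LG}, and we make no claim about long-range order in the full many-body ground state.

\end{document}
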